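\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ff}{\mathfrak f}
\newcommand{\rr}{\mathfrak r}
\newcommand{\ag}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ilimit}{\varprojlim\nolimits}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Limits of Functors and the Groups that Occur as Dimension Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mikhailov and Passi obtained the fourth dimension quotient of a group as the cokernel of a map between two limits over its free presentations. We determine, in every degree $n$, which groups occur as this cokernel: they are exactly the abelian groups annihilated by $\lcm(1,\ldots,n-2)$. This number is therefore the optimal constant in Sjogren's theorem, and for each prime $p$ some finite $p$-group has $D_{p+2}\neq\gamma_{p+2}$. We also compute the kernel term and its higher limits, and prove the same classification for Lie rings.
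\end{abstract}

\section{Introduction}

Let $\ag$ denote the augmentation ideal in the integral group ring of a group $G$. The dimension subgroup $D_n(G):=G\cap(1+\ag^n)$ contains the term $\gamma_n(G)$ of the lower central series. The dimension quotient $D_n(G)/\gamma_n(G)$ vanishes for $n\leq3$, but need not vanish for $n=4$, as Rips \cite{Rips} discovered. It is always abelian, by a theorem of Gupta and Kuz'min \cite{GK}. By a theorem of Sjogren (\cite{Sj}; see also \cite{Gupta}), it is annihilated by
$$
\prod_{j=1}^{n-2}\ell_j^{\binom{n-2}{j}},\qquad\text{where}\quad \ell_j:=\lcm(1,2,\ldots,j).
$$
Let $s(n)$ be the least positive integer annihilating $D_n(G)/\gamma_n(G)$ for all $G$. It is known that $s(4)=2$ (\cite{Passi}, \cite{Rips}) and that $s(5)$ is $2$ or $6$ (Tahara \cite{Tahara}). Using homotopy groups of spheres, Bartholdi and Mikhailov \cite{BM} proved that every abelian group of bounded exponent embeds in some dimension quotient. The degree $n$ in their theorem depends on the abelian group; their explicit example with $3$-torsion has $n=7$.

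\medskip
Dimension quotients can also be reached through limits over the category of free presentations $R\hookrightarrow F\twoheadrightarrow G$. Consider the functors
$$
\mathcal K_n:=\frac{R\cap\gamma_2(F)}{\gamma_2(R)(R\cap\gamma_n(F))},\qquad
\mathcal Q_n:=\frac{\gamma_2(F)}{\gamma_2(R)\gamma_n(F)}.
$$
The main theorem of Mikhailov and Passi \cite{MP} identifies $D_4(G)/\gamma_4(G)$ with the cokernel of $\ilimit\mathcal K_4\hookrightarrow\ilimit\mathcal Q_4$. Mikhailov recast this as a statement on boundary limits \cite{M24}, and recently proved that statement in all degrees \cite{M26}. These results leave open how large the cokernel can be and what structure it can have. Our main result answers both questions for every $n$.

\begin{theorem}\label{main}
Let $n\geq3$. For every group $G$ there is a natural short exact sequence
\begin{equation}\label{ses}
\ilimit\frac{R\cap\gamma_2(F)}{\gamma_2(R)(R\cap\gamma_n(F))}\hookrightarrow
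\ilimit\frac{\gamma_2(F)}{\gamma_2(R)\gamma_n(F)}\twoheadrightarrow\frac{D_n(G)}{\gamma_n(G)}.
\end{equation}
A group is isomorphic to its right hand term, for some $G$, if and only if it is abelian and its exponent divides $\ell_{n-2}$. In particular,
$$
s(n)=\lcm(1,2,\ldots,n-2).
$$
Moreover, for $2\leq k\leq n-2$ there is a finite group $G$ with $\gamma_n(G)=1$ and $D_n(G)\simeq\Z/k$. If $k$ is a power of a prime $p$, then $G$ can be taken to be a $p$-group.
\end{theorem}

The exactness of (\ref{ses}) follows at once from \cite{M26}. What is new is the classification, both the upper bound and the examples. It gives $s(5)=6$, which decides Tahara's alternative, and $s(6)=12$, where Sjogren's constant is $995328$. Sjogren's theorem implies that $D_n=\gamma_n$ for $p$-groups when $n\leq p+1$; Theorem \ref{main} shows that this range is best possible for every prime $p$.

\medskip
Our second result computes the left hand term of (\ref{ses}) and all its derived limits. We write $[R,{}_jF]$ for $[R,F,\ldots,F]$ with $j$ copies of $F$.

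\begin{theorem}\label{higher}
Let $n\geq3$.

\noindent(a) There is a natural exact sequence, whose first term is the Baer invariant,
$$
\frac{R\cap\gamma_n(F)}{[R,{}_{n-1}F]}\to H_2\big(G,\Z[G]/\ag^{n-1}\big)\twoheadrightarrow\ilimit\mathcal K_n .
$$
(b) There is a natural isomorphism $\ilimit^1\mathcal K_n\simeq\ag^2/\ag^n$, and $\ilimit^i\mathcal K_n=0$ for $i\geq2$.
\end{theorem}

Finally, for a Lie ring $L$, let $\delta_n(L)$ be the intersection of $L$ with the $n$th power of the augmentation ideal of its enveloping ring. Bartholdi and Passi (\cite{BP}, Section 7) suggested that an optimal exponent bound for $\delta_n(L)/\gamma_n(L)$ should be attainable. The arXiv version of \cite{BM} leaves open whether such a quotient can contain an element of order $p^2$.

\begin{theorem}\label{lie}
Let $n\geq3$. An abelian group is isomorphic to the additive group of $\delta_n(L)/\gamma_n(L)$, for some Lie ring $L$, if and only if its exponent divides $\ell_{n-2}$.
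\end{theorem}

The upper bound comes from the linear extension of $g\mapsto\log g$, the group version of the classical Eulerian projection onto Lie elements (\cite{Reu}, Chapter 3). The examples realize the denominator $k$ in the Dynkin--Specht--Wever formula. They trade divisibility of coefficients against commutator weight, a device that goes back to \cite{Rips} and is used systematically in \cite{BM}. No homotopy theory is needed.

\medskip
Section 2 collects the facts we quote, and Section 3 contains lemmas on exponentials, $N$-series and tensors. Sections 4, 5 and 6 contain the proofs of Theorems \ref{main}, \ref{higher} and \ref{lie}.

\section{Preliminaries}

Commutators are left-normed, and $[x,y]=x^{-1}y^{-1}xy$. For a presentation $G=F/R$, we write $\ff$ for the augmentation ideal of $\Z[F]$ and $\rr$ for the kernel of $\Z[F]\to\Z[G]$.

\subsection{Limits}
The limit of a group-valued functor on the free presentations of $G$ embeds in its value at any presentation $(F,R)$. It consists of the elements which have the same image under any two morphisms from $(F,R)$ to a common target (\cite{MP}, Section 2; \cite{M26}). For functors to abelian groups we use two facts from \cite{IM}. A constant functor has $\ilimit^i=0$ for $i\geq1$. A functor taking coproducts of presentations to direct sums has $\ilimit^i=0$ for all $i\geq0$. The latter applies to $U\otimes_{\Z[F]}\ff$, for any right $\Z[G]$-module $U$, and hence to
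\begin{equation}\label{additive}
\frac{\ff}{\rr\ff+\ff^n}=\frac{\Z[G]}{\ag^{n-1}}\otimes_{\Z[F]}\ff,\qquad
\frac{\ff^2}{\rr\ff+\ff^n}=\frac{\ag}{\ag^{n-1}}\otimes_{\Z[F]}\ff .
\end{equation}

Put $W:=F\cap(1+\rr\ff+\ff^n)$, so that $\gamma_2(R)\gamma_n(F)\subseteq W\subseteq\gamma_2(F)$. The next lemma is Mikhailov's \cite{M26}; we include its short proof.

\begin{lemma}\label{limit}
The image of $W$ in $G$ is $D_n(G)$, and $\ilimit\mathcal Q_n=W/\gamma_2(R)\gamma_n(F)$.
\end{lemma}
\begin{proof}
Clearly $W$ maps into $D_n(G)$. Every element of $\rr$ is congruent modulo $\rr\ff$ to $r-1$ for some $r\in R$. So if $w-1\in\rr+\ff^n$, then $wr^{-1}\in W$ for some $r\in R$.

Let $\alpha,\beta:(F,R)\to(E,S)$ be morphisms of presentations. The map $u\mapsto\alpha(u)\beta(u)^{-1}$ is a derivation $F\to S_{ab}$, so it defines a module homomorphism $\ff\to S_{ab}$. This homomorphism kills $\rr\ff$ and sends $\ff^n$ into the image of $[S,{}_{n-1}E]$. Hence $\alpha(w)\equiv\beta(w)$ modulo $\gamma_2(S)\gamma_n(E)$ for $w\in W$. Conversely, $w\mapsto w-1$ sends $\ilimit\mathcal Q_n$ to the limit of the first functor in (\ref{additive}), which is zero.
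\end{proof}

\subsection{Free Lie rings}
For a free abelian group $A$, let ${\sf L}^j(A)\subseteq A^{\otimes j}$ be the component of degree $j$ of the free Lie ring. We use the following classical results (see \cite{MKS}, Chapter 5, and \cite{Reu}).

The subgroup ${\sf L}^j(A)$ is a direct summand of $A^{\otimes j}$. For a free group $F$ we have $\ff^j/\ff^{j+1}=F_{ab}^{\otimes j}$, and $g\mapsto g-1$ identifies $\gamma_j(F)/\gamma_{j+1}(F)$ with ${\sf L}^j(F_{ab})$.

Every Lie ring over $\Z$ embeds in its enveloping ring \cite{Higgins}. Applying this to the quotient of the free Lie ring by the ideal generated by a subgroup $A'\subseteq A$, we get
\begin{equation}\label{pbw}
\ker\big({\sf L}^j(A)\to(A/A')^{\otimes j}\big)=[A',{}_{j-1}A].
\end{equation}

Let $\Lambda:=\Z[\Sigma_k]$ act on $k$-fold tensors on the left, a permutation $\sigma$ moving the factor in place $i$ to place $\sigma(i)$. Define $\theta\in\Lambda$ by $\theta(a_1\otimes\cdots\otimes a_k)=[a_1,\ldots,a_k]$. The Dynkin--Specht--Wever theorem says that $\theta^2=k\theta$. Let $\tr:\Lambda\to\Z$ be the coefficient of the identity permutation. Since $\tr(ab)=\tr(ba)$, we have
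\begin{equation}\label{trace}
\tr(\theta)=1,\qquad\tr(\theta\Lambda\theta)\subseteq k\Z .
\end{equation}

\subsection{$N$-series}
An $N$-series is a chain $H=H_1\supseteq H_2\supseteq\cdots$ of subgroups with $[H_i,H_j]\subseteq H_{i+j}$. For $j\geq1$, let $\Delta_j(H)$ be the span in $\Z[H]$ of the products $(h_1-1)\cdots(h_r-1)$ with $h_i\in H_{j_i}$ and $\sum j_i\geq j$. Put $\Delta_0(H):=\Z[H]$. These are two-sided ideals, and $\Delta_i(H)\Delta_j(H)\subseteq\Delta_{i+j}(H)$.

\section{Exponentials, $N$-series and tensors}

\subsection{An almost integral exponential}

\begin{lemma}\label{arith}
If $j_1,\ldots,j_m$ are positive integers with sum at most $r$, then $m!\,j_1\cdots j_m$ divides $\ell_r^m$.
\end{lemma}
\begin{proof}
Fix a prime $p$, and let $p^a\leq r<p^{a+1}$. Then $v_p(\ell_r)=a$ and $v_p(j_i)\leq a$ for all $i$. At most $p-1$ of the $j_i$ are divisible by $p^a$. Hence
$$
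v_p\big(\ell_r^m/j_1\cdots j_m\big)\geq\max(0,m-p+1).
$$
If $m<p$, then $v_p(m!)=0$. If $m\geq p$, then $v_p(m!)\leq\frac{m-1}{p-1}\leq m-p+1$.
\end{proof}

Fix $c\geq2$ and put $\ell:=\ell_{c-1}$. For a free group $F$, the ring $\mathcal A:=\Z[F]/\ff^{c+1}$ is torsion-free, and its unit group contains $F/\gamma_{c+1}(F)$. We denote an element of $F$ and its image in $\mathcal A$ by the same letter. Let $\mathfrak L\subset\Q\otimes\mathcal A$ be the rational Lie algebra generated by the logarithms of the free generators. By the Campbell--Hausdorff formula, $\exp\mathfrak L$ is a group containing the image of $F$.

For $u=\sum a_gg\in\Z[F]$, put $u_j:=\sum a_g(g-1)^j\in\ff^j$ and
\begin{equation}\label{Pi}
\Pi(u):=\exp\Big(\ell\sum a_g\log g\Big)
=1+\sum_{\substack{m\geq1,\ j_i\geq1\\ j_1+\cdots+j_m\leq c}}
\frac{(-1)^{j_1+\cdots+j_m-m}\,\ell^m}{m!\,j_1\cdots j_m}\,u_{j_1}\cdots u_{j_m}.
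\end{equation}
Thus $\Pi(u)\in\exp\mathfrak L$. Let $\varphi(u)\in\Q\otimes F_{ab}^{\otimes c}$ be the sum of the terms of (\ref{Pi}) with $j_1+\cdots+j_m=c$. Both $\Pi$ and $\varphi$ commute with homomorphisms of free groups. We have $\Pi(g)=g^\ell$ for $g\in F$, and $\varphi(g)=0$ for $g\in\gamma_2(F)$.

\begin{lemma}\label{exp}
(a) $\Pi(u)$ and $\varphi(u)$ depend only on $u$ modulo $\ff^{c+1}$.

\noindent(b) For every $u$ there are $h\in F$ and $\zeta\in\Q\otimes{\sf L}^c(F_{ab})$ such that
$$
\Pi(u)=h(1+\zeta),\qquad\zeta-\varphi(u)\in F_{ab}^{\otimes c}.
$$
\end{lemma}
\begin{proof}
(a) For $i\geq1$, the linear extension of $g\mapsto g^i$ is the diagonal ring homomorphism $\Z[F]\to\Z[F]^{\otimes i}$ followed by multiplication. It therefore preserves $\ff^{c+1}$. The map $u\mapsto u_j$ is an integral combination of these maps and the augmentation, so it preserves $\ff^{c+1}$ too.

(b) By Lemma \ref{arith} with $r=c-1$, we have $\Pi(u)-\varphi(u)\in\mathcal A$. Suppose that $\Pi(u)=hg$, where $h\in F$, $g\in\exp\mathfrak L$ and $g\equiv1$ modulo $\Q\ff^j$. This holds for $j=1$ with $h=1$. The class of $g-1$ in $\Q\otimes F_{ab}^{\otimes j}$ is that of $\log g$, so it is a rational Lie element. If $j<c$, this class is also integral, because $g=h^{-1}\Pi(u)\in\mathcal A+\Q\ff^c$. It then lies in ${\sf L}^j(F_{ab})$. Multiplying $h$ by a suitable element of $\gamma_j(F)$, we pass from $j$ to $j+1$.

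At $j=c$ we obtain $\Pi(u)=h(1+\zeta)=h+\zeta$. Finally, $\zeta-\varphi(u)=\Pi(u)-\varphi(u)-h$ lies in $\mathcal A\cap\Q\ff^c=F_{ab}^{\otimes c}$.
\end{proof}

\subsection{From $N$-series to lower central series}
The following lemma uses the polynomial sequences of Lazard \cite{Lazard} and Leibman \cite{Leibman}, described by means of Host--Kra cube groups as in \cite{GTZ}. We claim no novelty for this construction.

\begin{lemma}\label{embed}
Let $H$ have an $N$-series with $H_n=1$, where $n\geq2$. There is a group $G\supseteq H$ such that $\gamma_n(G)=1$ and
$$
H\cap D_j(G)=H\cap(1+\Delta_j(H))\quad\text{for all }j\geq1.
$$
\end{lemma}
\begin{proof}
For $\nu\in\{0,1\}^r$ and $S\subseteq\{1,\ldots,r\}$, put $\nu_S:=\prod_{i\in S}\nu_i$. Let $K_j^r$ be the group of functions $\{0,1\}^r\to H$ generated by all $\nu\mapsto h^{\nu_S}$ with $h\in H_{j+|S|}$. Since $[h^{\nu_S},g^{\nu_{S'}}]=[h,g]^{\nu_{S\cup S'}}$, the groups $K_j^r$, $j\geq1$, form an $N$-series of $K_1^r$. The two restriction maps $K_j^{r+1}\to K_j^r$, given by $\nu_{r+1}=0$ and $\nu_{r+1}=1$, agree modulo $K_{j+1}^r$, as one sees on generators.

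Let $\mathcal P_j$ consist of the functions $f:\Z\to H$ such that $\nu\mapsto f(t+\nu_1+\cdots+\nu_r)$ lies in $K_j^r$ for all $t\in\Z$ and $r\geq0$. These groups form an $N$-series of $\mathcal P:=\mathcal P_1$. Taking $r=0$, we see that the elements of $\mathcal P_j$ take values in $H_j$; so $\mathcal P_n=1$. Put $G:=\mathcal P\rtimes\langle T\rangle$, where $T$ is the shift, so that $[f,T](t)=f(t)^{-1}f(t+1)$. The property of the restriction maps gives $[\mathcal P_j,T]\subseteq\mathcal P_{j+1}$. Hence $\gamma_j(G)\subseteq\mathcal P_j$ for $j\geq2$, and $\gamma_n(G)=1$.

Embed $H$ in $\mathcal P$ as the constant functions. For $h\in H_j$, the function $f(t)=h^{\binom t{j-1}}$ lies in $\mathcal P$, because
$$
\binom{t+\nu_1+\cdots+\nu_r}{j-1}=\sum_{|S|\leq j-1}\binom t{j-1-|S|}\nu_S .
$$
Thus $h=[f,{}_{j-1}T]\in\gamma_j(G)$. It follows that $\Delta_j(H)\subseteq\ag^j$.

Conversely, let $G$ act on $\Z[\mathcal P]$, with $\mathcal P$ acting by left multiplication and $T$ by conjugation. It preserves each $\Delta_i(\mathcal P)$ and acts trivially on $\Delta_i(\mathcal P)/\Delta_{i+1}(\mathcal P)$. If $h\in H\cap D_j(G)$, then $h-1=(h-1)\cdot1\in\Delta_j(\mathcal P)$. Evaluation at $t=0$ gives $h-1\in\Delta_j(H)$.
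\end{proof}

\subsection{A Lie element killed by quadratic relations}\label{tensors}
Fix $k\geq2$. Let $V$ be the free abelian group on symbols $\hat\rho$ $(\rho\in\Sigma_k)$ and $t_2,\ldots,t_k$. Extend $\rho\mapsto\hat\rho$ linearly to $\Lambda$, and put $\mathbf t:=t_2\otimes\cdots\otimes t_k$. Define a $\Lambda$-homomorphism $\phi:V^{\otimes k}\to\Lambda$ by
$$
\phi\big(\sigma(\hat\rho\otimes\mathbf t)\big)=\sigma\rho\qquad(\sigma,\rho\in\Sigma_k)
$$
and by zero on all other basis tensors. Put
$$
\omega:=\theta(\hat1\otimes\mathbf t)=[\hat1,t_2,\ldots,t_k],\qquad\text{so that}\quad\phi(\omega)=\theta .
$$
Let $\tau_i$ be the transposition $(1\ i)$. List as $(u_z,v_z)$, $z=1,\ldots,m$, all pairs of the forms
$$
(\hat\rho,\hat\sigma),\qquad(t_i,t_i),\qquad(\hat\rho+t_i,\ t_i-\widehat{\tau_i\rho}),\qquad(\hat\theta,t_2),
$$
where $\rho,\sigma\in\Sigma_k$ and $2\leq i\leq k$. Let $J$ be the $\Lambda$-submodule of $V^{\otimes k}$ generated by the subgroups $u_z\otimes v_z\otimes V^{\otimes k-2}$.

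\begin{lemma}\label{pairs}
We have $\phi(J)\subseteq\Lambda\theta$ and $\omega\in J$.
\end{lemma}
\begin{proof}
Pairs of the first two kinds contribute zero to $\phi(J)$, and the last pair contributes elements of $\Lambda\theta$. Modulo the first two kinds, a pair of the third kind gives the tensors
\begin{equation}\label{swap}
\big(\hat\rho\otimes t_i-t_i\otimes\widehat{\tau_i\rho}\big)\otimes\mathbf u .
\end{equation}
Let $\mathbf u$ be a basis tensor. Then $\phi$ kills both terms of (\ref{swap}) unless $\mathbf u$ is an arrangement of the $t_j$ with $j\neq i$. In that case (\ref{swap}) equals
$$
\sigma\big(\hat\rho\otimes\mathbf t-\tau_i(\widehat{\tau_i\rho}\otimes\mathbf t)\big)
$$
for some $\sigma\in\Sigma_k$, and $\phi$ kills this difference. This proves the first assertion.

It also shows that $\tau_i(\hat\rho\otimes\mathbf t)\equiv\widehat{\tau_i\rho}\otimes\mathbf t$ modulo $J$. The $\tau_i$ generate $\Sigma_k$, so $\omega=\theta(\hat1\otimes\mathbf t)\equiv\hat\theta\otimes\mathbf t\equiv0$ modulo $J$.
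\end{proof}

We now imitate these quadratic relations by a filtration of an abelian group. For a positive integer $q$, put
$$
d_z:=q^{2m+2-2z},\qquad d:=q^{3m+3},\qquad M:=q^{4m+4}.
$$
Let $A$ be the free abelian group whose basis $X$ consists of the basis of $V$ and new symbols $x_z,y_z$ $(1\leq z\leq m)$. Let $B\subseteq A$ be generated by $dV$ and all $d_zx_z$ and $y_z$. Let $C\subseteq A$ be generated by the elements
$$
\alpha_z:=q^{-z}Mx_z-Mv_z,\qquad\beta_z:=d_zy_z-q^{-z}Mu_z .
$$
Then $dA\subseteq B$. Since $qd$ divides $q^{-z}M$, we also have $C\subseteq B$.

\begin{lemma}\label{filtered}
(a) $M\omega$ lies in the $\Lambda$-submodule of $A^{\otimes k}$ generated by $C\otimes A^{\otimes k-1}$ and the subgroups $y_z\otimes d_zx_z\otimes A^{\otimes k-2}$.

\noindent(b) There is a $\Lambda$-homomorphism $\Phi:A^{\otimes k}\to\Lambda$, extending $\phi$, such that
$$
\Phi(B\otimes B\otimes A^{\otimes k-2})\subseteq qM\Lambda,\qquad
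\Phi(C\otimes A^{\otimes k-1})\subseteq M\Lambda\theta+qM\Lambda .
$$
\end{lemma}
\begin{proof}
(a) This follows from $\omega\in J$ and the identity
$$
Mu_z\otimes v_z=y_z\otimes d_zx_z-\beta_z\otimes x_z-u_z\otimes\alpha_z .
$$

(b) Define $\pi:A\to V$ as the identity on $V$ and by
$$
\pi(x_z)=q^zv_z,\qquad\pi(y_z)=q^{2m+2+z}u_z .
$$
Then $\pi(C)=0$. Call a basis tensor of $A^{\otimes k}$ \emph{admissible} if it has at most one factor of type $x$, at most one factor of type $y$, and $z'<z$ whenever both $x_{z'}$ and $y_z$ occur. Let $\Phi$ be $\phi\circ\pi^{\otimes k}$ on the admissible basis tensors and zero on the others. This is a $\Lambda$-homomorphism extending $\phi$.

The generators of $B$ are $de$ (with $e$ in the basis of $V$), $d_zx_z$ and $y_z$. Their images under $\pi$ are divisible by $q^{3m+3}$, $q^{2m+2-z}$ and $q^{2m+2+z}$ respectively; all of them are divisible by $q^{m+2}$. Consider a tensor made of two such generators and $k-2$ elements of $X$. If one of the two generators is $de$, the value of $\Phi$ is divisible by $q^{3m+3}q^{m+2}=qM$. Otherwise the value is zero, unless the two generators are $y_z$ and $d_{z'}x_{z'}$ with $z'<z$. It is then divisible by $Mq^{z-z'}$. This proves the first inclusion.

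For the second, we evaluate $\Phi$ on $\alpha_z\otimes\mathbf u$ and $\beta_z\otimes\mathbf u$ for a basis tensor $\mathbf u$.
\begin{itemize}
\item If $\mathbf u\in V^{\otimes k-1}$, both values are zero, because $\pi(C)=0$.
\item Suppose that $\mathbf u$ has a factor of type $y$. Then $\Phi(y_z\otimes\mathbf u)=0$. All other terms of $\alpha_z$ and $\beta_z$ have coefficients divisible by $d$, and the factor of type $y$ contributes a multiple of $q^{m+2}$. So both values lie in $qM\Lambda$.
\item If $\mathbf u$ has two or more factors of type $x$, both values are zero.
\item Suppose that the only factor of $\mathbf u$ outside $V$ is $x_{z'}$. Then $\Phi(\alpha_z\otimes\mathbf u)=-M\Phi(v_z\otimes\mathbf u)\in qM\Lambda$. If $z'<z$, then $\Phi(\beta_z\otimes\mathbf u)=0$, because $\pi(\beta_z)=0$. If $z'\geq z$, then
$$
\Phi(\beta_z\otimes\mathbf u)=-Mq^{z'-z}\phi(u_z\otimes\mathbf u'),
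$$
where $\mathbf u'$ is $\mathbf u$ with $x_{z'}$ replaced by $v_{z'}$. This lies in $qM\Lambda$ if $z'>z$, and in $M\Lambda\theta$ if $z'=z$, by Lemma \ref{pairs}.
\end{itemize}
These cases are exhaustive.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The exact sequence}
The functor $\mathcal K_n$ is the kernel of $\mathcal Q_n\to\gamma_2(G)/\gamma_n(G)$. Hence $\ilimit\mathcal K_n$ is the kernel of $\ilimit\mathcal Q_n\to\gamma_2(G)/\gamma_n(G)$. By Lemma \ref{limit}, the image of this map is $D_n(G)/\gamma_n(G)$. This gives (\ref{ses}).

\subsection{The upper bound}\label{upper}
The group $D_n(G)/\gamma_n(G)$ is abelian by \cite{GK}. Put $c=n-1$ and $\ell=\ell_{n-2}$. An element of $D_n(G)\subseteq\gamma_2(G)$ has a lift $w\in\gamma_2(F)$, and
$$
w\equiv1+\sum_ia_i(r_i-1)f_i\pmod{\ff^{c+1}}
$$
for some finite family of $a_i\in\Z$, $r_i\in R$, $f_i\in F$. Let $E$ be the free product of $F$ with the free group on new letters $e_i$. Define $\partial_0,\partial_1:E\to F$ as the identity on $F$ and by $\partial_0(e_i)=r_i$, $\partial_1(e_i)=1$. These two homomorphisms agree modulo $R$. The element
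$$
v:=1+\sum_ia_i(e_i-1)f_i\in\Z[E]
$$
satisfies $\partial_0v\equiv w$ modulo $\ff^{c+1}$, and $\partial_1v=1$.

By Lemma \ref{exp}(b), $\Pi(v)=h(1+\zeta)$, where $h\in E$, the tensor $\zeta$ is a rational Lie element of degree $c$, and $\eta:=\zeta-\varphi(v)$ lies in $E_{ab}^{\otimes c}$. By naturality and Lemma \ref{exp}(a),
$$
\partial_0\Pi(v)=w^\ell,\qquad\partial_1\Pi(v)=1,\qquad\partial_0\varphi(v)=\partial_1\varphi(v)=0 .
$$
Elements of degree $c$ are central, so in $\Q\otimes\mathcal A$ we have
$$
w^\ell=\partial_0(h)\,\partial_1(h)^{-1}(1+\xi),\qquad
\xi:=\partial_0\zeta-\partial_1\zeta=\partial_0\eta-\partial_1\eta .
$$
The first expression for $\xi$ shows that it is a rational Lie element. The second shows that it is integral and has zero image in $G_{ab}^{\otimes c}$. Apply (\ref{pbw}) to the image of $R$ in $F_{ab}$: it follows that $1+\xi$ is the image of an element of $[R,{}_{c-1}F]$. Also $\partial_0(h)\partial_1(h)^{-1}\in R$. Therefore $w^\ell\in R\gamma_n(F)$, and so $\ell_{n-2}$ annihilates $D_n(G)/\gamma_n(G)$.

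\subsection{An $N$-series with a dimension element}\label{example}
Let $2\leq k\leq n-2$ and put $b:=n-k\geq2$. Choose a positive integer $\kappa$ which clears the denominators, in total degrees less than $b$, of the power series
$$
\frac{Y}{\log(1+Y)}\cdot\frac{\log(1+Z)}{Z}.
$$
Carry out the construction of Section \ref{tensors} with $q:=n!\,\kappa\,k\,(k!)^k$.

Let $F$ now be the free group on $X$, so that $F_{ab}=A$. Order $X$. For $a=\sum n_ee\in A$, where $e$ runs over $X$, put $\tilde a:=\prod e^{n_e}\in F$. Let $P$ be the normal closure of the elements $e^d$ (with $e$ in the basis of $V$), $x_z^{d_z}$ and $y_z$. Let $Q$ be the normal closure of the elements $\tilde\alpha_z$ and $\tilde\beta_z$. Then $Q\subseteq P$, and the image of $Q$ in $A$ is $C$.

Give the elements of $F$, $P$, $Q$ the weights $1$, $b$, $b+1$ respectively. Let $F_j$ be generated by the iterated commutators of such elements, of any length $\geq1$ and any bracketing, with total weight at least $j$. This is an $N$-series; write $\Delta_j:=\Delta_j(F)$. Put
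$$
g:=[\hat1,t_2,\ldots,t_k]\in F,\qquad w:=g^M .
$$
We shall prove that
\begin{equation}\label{claim}
w-1\in\Delta_n,\qquad w^j-1\notin\Delta_{n+1}+(F_n-1)\Z[F]\quad\text{if }k\nmid j .
\end{equation}

\medskip\noindent\emph{The first assertion.}
For $e\in X$, put $Y=e-1$ and $Z=e^d-1$. Then $Z\in\Delta_b$, because $e^d\in P$. In $\Q[Y]/(Y^b)$ we have
$$
dY=\frac{Y}{\log(1+Y)}\cdot\frac{\log(1+Z)}{Z}\cdot Z .
$$
Hence $\kappa dY$ lies in the ideal $(Z,Y^b)$ of $\Z[Y]$. The elements $e-1$ generate $\ff$ as an ideal, so
\begin{equation}\label{kill}
\kappa d\,\ff\subseteq\Delta_b .
\end{equation}
If $qd$ divides an integer $r$, then $\kappa d$ divides $\binom rj$ for $1\leq j\leq n$. The binomial expansion and (\ref{kill}) then give
\begin{equation}\label{power}
e^r-1\equiv r(e-1)\pmod{\Delta_{b+1}},\qquad g^M-1\equiv M(g-1)\pmod{\Delta_n}.
\end{equation}
For the second congruence we use $(g-1)^2\in\ff^{k+1}$ and $\kappa d\,\ff^{k+1}\subseteq\Delta_{b+k}=\Delta_n$.

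Let $\iota:A\to\ff$ be the additive map with $\iota(e)=e-1$ for $e\in X$, and extend it multiplicatively to tensors. Each of $\tilde\alpha_z$, $\tilde\beta_z$ is a product of elements of $P$. Every factor is a power $e^r$ with $qd\mid r$, except for $y_z^{d_z}$; for this factor, $y_z^{d_z}-1\equiv d_z(y_z-1)$ modulo $\Delta_{2b}$. Since $\Delta_{2b}\subseteq\Delta_{b+1}$, we obtain from (\ref{power})
$$
\iota(\alpha_z)\equiv\tilde\alpha_z-1\equiv0,\qquad\iota(\beta_z)\equiv\tilde\beta_z-1\equiv0\pmod{\Delta_{b+1}}.
$$
Thus $\iota(C)\subseteq\Delta_{b+1}$. Also $\iota(y_z)\in\Delta_b$ and $\iota(d_zx_z)\in\Delta_b+\ff^2\subseteq\Delta_2$. By Lemma \ref{filtered}(a), $\iota(M\omega)\in\Delta_{b+k}=\Delta_n$. Finally, $g-1\equiv\iota(\omega)$ modulo $\ff^{k+1}$, and $M\ff^{k+1}\subseteq\Delta_n$. So (\ref{power}) gives $w-1\in\Delta_n$.

\medskip\noindent\emph{The second assertion.}
Let $\mathcal T:=\bigoplus_{r=0}^k(k!)^{-r}A^{\otimes r}$ be the tensor ring on $(k!)^{-1}A$, truncated above degree $k$. Let $\bb$ be its ideal generated by $(k!)^{-1}B$. The assignment $e\mapsto\exp(e)$, $e\in X$, defines a ring homomorphism $\mu:\Z[F]\to\mathcal T$, and $\mu(P)\subseteq1+\bb$.

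Write $\mathcal T^{\geq j}$ for the part of degree at least $j$, and consider the ideals
$$
I_j:=\mathcal T^{\geq j}+(\bb\cap\mathcal T^{\geq j-b})+\bb^2 .
$$
We have $I_iI_j\subseteq I_{i+j}$, $\mu(F)\subseteq1+I_1$ and $\mu(P)\subseteq1+I_{b+1}$. Hence $\mu(F_j)\subseteq1+I_j$ and $\mu(\Delta_j)\subseteq I_j$. As $n+1-b=k+1$, it follows that
\begin{equation}\label{b2}
\mu(\Delta_{n+1})\subseteq\bb^2 .
\end{equation}

Next consider a generating commutator of $F_n$. If at least two of its entries have weight $b$ or $b+1$, it lies in $[P,P]$, and its image lies in $1+\bb^2$. Otherwise, either its length exceeds $k$ and its image is $1$, or its length is $k$ and one entry belongs to $Q$. In the last case its image is $1$ plus a Lie bracket of length $k$ with one entry in $C$. By the Jacobi identity, such a bracket lies in $\theta(C\otimes A^{\otimes k-1})$. Consequently
\begin{equation}\label{Fn}
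\mu\big((F_n-1)\Z[F]\big)\subseteq\bb^2+\theta(C\otimes A^{\otimes k-1}).
\end{equation}

Define an additive map $\chi:\mathcal T\to\Q$ by applying $\tr\circ\,\Phi$ to the component of degree $k$. By Lemma \ref{filtered}(b) and (\ref{trace}),
\begin{gather*}
\chi(\bb^2)\subseteq(k!)^{-k}qM\Z\subseteq kM\Z,\\
\chi\big(\theta(C\otimes A^{\otimes k-1})\big)\subseteq M\tr(\theta\Lambda\theta)+qM\Z\subseteq kM\Z .
\end{gather*}
On the other hand, $\mu(w^j-1)=jM\omega$, and $\chi(jM\omega)=jM\tr(\theta)=jM$. Together with (\ref{b2}) and (\ref{Fn}), this completes the proof of (\ref{claim}).

\subsection{The realization}
Apply Lemma \ref{embed} to $H=F/F_n$ with the induced $N$-series. By (\ref{claim}), we get a group $G_0$ with $\gamma_n(G_0)=1$ and an element $w\in D_n(G_0)$ such that $w^j\notin D_{n+1}(G_0)$ whenever $k\nmid j$. The relation $w-1\in\ag_0^n$ involves finitely many group elements, so we may assume that $G_0$ is finitely generated. By Section \ref{upper}, $w$ has finite order.

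The ring $\mathcal R:=\Z[G_0]/\ag_0^{n+1}$ is finitely generated as an abelian group. Choose $r\geq1$ such that the finitely many non-zero elements of $\mathcal R$ of the form $w^j-1$ remain non-zero in $\mathcal R/r\mathcal R$. Let $G_1$ be the image of $G_0$ in the unit group of this finite ring. Then $G_1$ is finite, $\gamma_n(G_1)=D_{n+1}(G_1)=1$, and the order of $w\in D_n(G_1)$ is divisible by $k$.

Since $[D_n(G_1),G_1]\subseteq D_{n+1}(G_1)=1$, the group $D_n(G_1)$ is central. It has a subgroup $N$ with $D_n(G_1)/N\simeq\Z/k$. Put $G:=G_1/N$. As $N-1\subseteq\ag_1^n$, we have $\Z[G]/\ag^n=\Z[G_1]/\ag_1^n$. Therefore
$$
\gamma_n(G)=1,\qquad D_n(G)=D_n(G_1)/N\simeq\Z/k .
$$

Both $D_n$ and $\gamma_n$ commute with restricted direct products, by functoriality with respect to the inclusions and projections of the factors. If $k$ is a power of $p$, we may thus replace the finite nilpotent group $G$ by its Sylow $p$-subgroup. By Pr\"ufer's theorem, an abelian group annihilated by $\ell_{n-2}$ is a direct sum of cyclic groups of prime power orders at most $n-2$. It is therefore the $n$th dimension quotient of a restricted direct product of the groups just constructed. \qed

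\section{Proof of Theorem \ref{higher}}

By Lemma \ref{limit}, at every presentation we have
\begin{equation}\label{limK}
\ilimit\mathcal K_n=\frac{R\cap W}{\gamma_2(R)(R\cap\gamma_n(F))}.
\end{equation}

\noindent(a) Consider the relation sequence $R_{ab}\hookrightarrow\ff/\rr\ff\twoheadrightarrow\ag$ of left $\Z[G]$-modules, whose middle term is free. Tensoring it with $\Z[G]/\ag^{n-1}$ gives
$$
H_2\big(G,\Z[G]/\ag^{n-1}\big)=\ker\Big(\frac{R}{\gamma_2(R)[R,{}_{n-1}F]}\to\frac{\ff}{\rr\ff+\ff^n}\Big)
=\frac{R\cap W}{\gamma_2(R)[R,{}_{n-1}F]}.
$$
The quotient of this group by the image of $R\cap\gamma_n(F)$ is (\ref{limK}).

\medskip\noindent(b) The map $r\mapsto r-1$ yields a sequence of functors
$$
0\to\ilimit\mathcal K_n\to\mathcal K_n\to\frac{\ff^2}{\rr\ff+\ff^n}\to\frac{\ag^2}{\ag^n}\to0 .
$$
It is exact at $\mathcal K_n$ by (\ref{limK}). It is exact at the next term because $\rr=(R-1)+\rr\ff$ and $R\cap(1+\ff^2)=R\cap\gamma_2(F)$. The two end terms are constant, and all limits of the third term vanish, by (\ref{additive}). Let $\mathcal J$ be the image of the middle map. The long exact sequences give
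$$
\ilimit^i\mathcal K_n\simeq\ilimit^i\mathcal J\simeq\ilimit^{i-1}(\ag^2/\ag^n),\qquad i\geq1 .
$$
The last group is $\ag^2/\ag^n$ for $i=1$ and zero for $i\geq2$. \qed

\section{Proof of Theorem \ref{lie}}

\noindent\emph{The upper bound.}
Let $L=F/R$, where $F$ is now a free Lie ring. Put $c=n-1$ and $\ell=\ell_{c-1}$. Let $\psi_j$ be the $j$th convolution power of the projection of the enveloping ring $U(F)$ onto its augmentation ideal. The maps $\psi_j$ preserve degrees, vanish in degrees less than $j$, and commute with homomorphisms of free Lie rings. They kill $F$ for $j\geq2$. The sum $\sum_j(-1)^{j-1}\psi_j/j$ is a projection of $\Q\otimes U(F)$ onto $\Q\otimes F$ (\cite{Reu}, Chapter 3).

We work modulo degrees greater than $c$. Let $\Pi$ be $\ell$ times this projection, and put $\varphi:=(-1)^{c-1}\ell\psi_c/c$. Then $\Pi-\varphi$ is integral. Hence, for every $u$, we can write $\Pi(u)=h+\zeta$, where $h\in F$, $\zeta$ is a rational Lie element of degree $c$, and $\zeta-\varphi(u)$ is integral.

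If $w\in F$ represents an element of $\delta_n(L)$, then $w\equiv\sum f_ir_if_i'$ with $r_i\in R$ and $f_i,f_i'\in U(F)$. Adjoin free generators $e_i$ to $F$. Define $\partial_0,\partial_1$ as the identity on $F$ and by $\partial_0e_i=r_i$, $\partial_1e_i=0$. Decompose $\Pi(v)=h+\zeta$ for $v=\sum f_ie_if_i'$, and put $\eta=\zeta-\varphi(v)$. Since $\varphi(w)=0$, we get
$$
\ell w\equiv(\partial_0h-\partial_1h)+\xi,\qquad\xi=\partial_0\zeta-\partial_1\zeta=\partial_0\eta-\partial_1\eta .
$$
The first summand lies in $R$. The second is an integral Lie element with zero image in $L_{ab}^{\otimes c}$, so it lies in $R+\gamma_n(F)$ by (\ref{pbw}). Thus $\ell\,\delta_n(L)\subseteq\gamma_n(L)$.

\medskip\noindent\emph{The examples.}
Let $2\leq k\leq n-2$ and $b=n-k$. Take the data of Section \ref{tensors} with $q=k$, and let $F$ be the free Lie ring on $X$. Give the elements of $A$, $B$, $C$ the weights $1$, $b$, $b+1$. Let $F_j$ be spanned by their brackets of total weight at least $j$. This is a graded ideal, and the component of degree $k$ of $F_n$ is contained in
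$$
\Lambda(B\otimes B\otimes A^{\otimes k-2})+\theta(C\otimes A^{\otimes k-1}).
$$
By Lemma \ref{filtered}(b) and (\ref{trace}), $\tr\circ\,\Phi$ maps this subgroup into $kM\Z$. It maps $M\omega$ to $M$. Hence $jM\omega\neq0$ in $H:=F/F_n$ whenever $k\nmid j$.

Let $H_j$ be the image of $F_j$, and let $t^{[r]}$ denote divided powers of a variable $t$. Inside the tensor product of $H$ with the divided power ring, put
$$
\mathcal P_j:=\bigoplus_{r\geq0}H_{j+r}\,t^{[r]}.
$$
Then $[\mathcal P_i,\mathcal P_j]\subseteq\mathcal P_{i+j}$, and the derivation $\partial=d/dt$ maps $\mathcal P_j$ into $\mathcal P_{j+1}$. The Lie ring $L:=\mathcal P_1\rtimes\Z\partial$ contains $H$, has a finitely generated additive group, and satisfies $\gamma_n(L)=0$. For $h\in H_j$ we have $h=\partial^{j-1}(ht^{[j-1]})\in\gamma_j(L)$. So $B$ maps into $\gamma_b(L)$ and $C$ into $\gamma_{b+1}(L)$. Since $2b+k-2\geq n$, Lemma \ref{filtered}(a) gives $M\omega\in\delta_n(L)$.

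By the upper bound, $\delta_n(L)$ is finite, and we have seen that its exponent is divisible by $k$. It is central, because the adjoint action gives $[L,\delta_n(L)]\subseteq\gamma_{n+1}(L)$, as observed in \cite{IMP}. Factoring out a subgroup of $\delta_n(L)$ with quotient $\Z/k$, we obtain a Lie ring with $\gamma_n=0$ and $\delta_n\simeq\Z/k$. Direct sums of these rings realize every abelian group annihilated by $\ell_{n-2}$. \qed

\medskip\noindent{\bf Remark.}
If $\ell_{c-1}$ is replaced by $\ell_c$ in (\ref{Pi}), then all the coefficients are integers, by Lemma \ref{arith}. The proof of Lemma \ref{exp}(b) then shows that $\Pi$ takes values in $F/\gamma_{c+1}(F)$. Two elements of $\Z[F]$ that are congruent modulo $\rr$ are the images of one element of $\Z[E]$ under maps $\partial_0,\partial_1$ as in Section \ref{upper}. So $\Pi$ descends to a natural map of sets
$$
\Z[G]/\ag^n\to G/\gamma_n(G),
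$$
which sends each $g\in G$ to $g^{\ell_{n-1}}$.

\begin{thebibliography}{99}

\bibitem{BM} L. Bartholdi and R. Mikhailov, \emph{Group and Lie algebra filtrations and homotopy groups of spheres}, J. Topol. 16 (2023); arXiv:1805.10894.

\bibitem{BP} L. Bartholdi and I. B. S. Passi, \emph{Lie dimension subrings}, Internat. J. Algebra Comput. 25 (2015); arXiv:1308.2118.

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012), 1231--1372.

\bibitem{Gupta} N. Gupta, \emph{Free Group Rings}, Contemp. Math. 66, Amer. Math. Soc., 1987.

\bibitem{GK} N. Gupta and Yu. Kuz'min, \emph{On varietal quotients defined by ideals generated by Fox derivatives}, J. Pure Appl. Algebra 78 (1992), 165--172.

\bibitem{Higgins} P. J. Higgins, \emph{Baer invariants and the Birkhoff--Witt theorem}, J. Algebra 11 (1969), 469--482.

\bibitem{IMP} V. Ionin, R. Mikhailov and T. Petrov, \emph{Dimension subrings of Lie rings}, arXiv:2610.02042.

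\bibitem{IM} S. O. Ivanov and R. Mikhailov, \emph{A higher limit approach to homology theories}, J. Pure Appl. Algebra 219 (2015), 1915--1939.

\bibitem{Lazard} M. Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. 71 (1954), 101--190.

\bibitem{Leibman} A. Leibman, \emph{Polynomial sequences in groups}, J. Algebra 201 (1998), 189--206.

\bibitem{MKS} W. Magnus, A. Karrass and D. Solitar, \emph{Combinatorial Group Theory}, Interscience, 1966.

\bibitem{M24} R. Mikhailov, \emph{Dimension quotients as boundary limits}, arXiv:2405.03979.

\bibitem{M26} R. Mikhailov, \emph{Dimension quotients as boundary limits: the general case}, arXiv:2608.22327.

\bibitem{MP} R. Mikhailov and I. B. S. Passi, \emph{Dimension quotients, Fox subgroups and limits of functors}, arXiv:1703.08304.

\bibitem{Passi} I. B. S. Passi, \emph{Dimension subgroups}, J. Algebra 9 (1968), 152--182.

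\bibitem{Reu} C. Reutenauer, \emph{Free Lie Algebras}, Oxford University Press, 1993.

\bibitem{Rips} E. Rips, \emph{On the fourth integer dimension subgroup}, Israel J. Math. 12 (1972), 342--346.

\bibitem{Sj} J. A. Sjogren, \emph{Dimension and lower central subgroups}, J. Pure Appl. Algebra 14 (1979), 175--194.

\bibitem{Tahara} K.-I. Tahara, \emph{The augmentation quotients of group rings and the fifth dimension subgroups}, J. Algebra 71 (1981), 141--173.

\end{thebibliography}

\end{document}
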